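\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}

\title{K\"ahler metrics with Ricci curvature bounded below:\\ which singular metrics can be approximated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a normal projective variety of complex dimension $n$, let $L$ be an ample line bundle, and let $\omega\in 2\pi c_1(L)$ be a closed positive current with bounded potentials. We call $\omega$ a \emph{Ricci limit} if it is the limit of polarized K\"ahler manifolds with Ricci curvature bounded below and diameter bounded above; Definition \ref{def:limit} gives the details. Chen, Donaldson and Sun \cite{CDS} proved that a K\"ahler-Einstein metric with cone singularities along a smooth pluri-anticanonical divisor is a Ricci limit. In the other direction Liu and Sz\'ekelyhidi \cite{LS}, extending \cite{DS}, proved that every Gromov-Hausdorff limit of such manifolds is a normal projective variety. In this paper we determine exactly which varieties and which metrics occur.

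A \emph{smoothing} of $(X,L)$ is a flat projective family $\cX\to C$ over a smooth pointed curve $(C,0)$, together with a relatively ample line bundle (also written $L$), whose central fibre is $(X,L)$ and whose other fibres $X_t$ are smooth. It is \emph{$\QQ$-Gorenstein} if $K_{\cX}$ is $\QQ$-Cartier. Let $\kappa\in\QQ$, and let $\sigma=(\sigma_j)$ be finitely many sections of $-m(K_{\cX/C}+\kappa L)$ over $\cX\setminus X_{sing}$, where $m>0$ and $m\kappa\in\mathbb Z$. Once a Hermitian metric on $L$ is fixed,
\[
\mu_\sigma=\Big(\sum_j|\sigma_j|^2\Big)^{-1/m}
\]
is a volume form, possibly with poles, on the smooth part of each fibre. Our criterion is the following.

\medskip
\noindent$(S_\kappa)$\quad \emph{There are a smoothing, sections $\sigma_j$ as above with no common zero outside $X$, and a constant $c>0$, such that $\omega^n\geq c\,\mu_\sigma$ on $X_{reg}$.}

\begin{theo}\label{thm1}
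The current $\omega$ is a Ricci limit if and only if there is $\kappa\in\QQ$ such that $\Ric(\omega)\geq\kappa\omega$ and $(S_\kappa)$ holds.
\end{theo}

The same condition controls the best lower bound.

\begin{theo}\label{thm2}
Let $\kappa\in\QQ$. If $\Ric(\omega)\geq\kappa\omega$ and $(S_\kappa)$ holds, then $\omega$ is a Ricci limit of smooth metrics with $\Ric(\omega_i)\geq\kappa_i\omega_i$ and $\kappa_i\to\kappa$. If $\kappa>0$ the converse is also true.
\end{theo}

When $\omega$ is a smooth K\"ahler metric on a dense Zariski open set, the Gromov-Hausdorff limit is the metric completion of that set (Proposition \ref{prop:dist}). The approximation theorem of \cite{CDS} is the case of the trivial family, followed by a rescaling which restores the exact constant. For the underlying varieties, and for Einstein metrics, the criterion becomes purely algebraic.

\begin{cor}\label{cor:var}
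The polarized variety $(X,L)$ carries a Ricci limit if and only if there are a smoothing $\cX$ and an effective $\QQ$-divisor $\Delta$ on $\cX$, not containing $X$, such that $K_{\cX}+\Delta$ is $\QQ$-Cartier and $(X,\Delta|_X)$ is klt.
\end{cor}

\begin{cor}\label{cor:KE}
If $(X,L)$ has a $\QQ$-Gorenstein smoothing, then every $\omega$ with Ricci curvature bounded below is a Ricci limit. If $X$ is klt and $\Ric(\omega)=\lambda\omega$, then $\omega$ is a Ricci limit if and only if $(X,L)$ has a $\QQ$-Gorenstein smoothing; in that case the lower Ricci bounds can be chosen to tend to $\lambda$.
\end{cor}

The first assertion covers the K\"ahler-Einstein metrics of klt pairs $(X,\Delta)$, with no hypothesis that $\Delta$ deforms. In dimension two we can list the singularities.

\begin{theo}\label{thm3}
A normal surface singularity occurs on a Ricci limit if and only if it is a cyclic quotient singularity or a rational double point. Every polarized toric surface carries a Ricci limit. In any dimension, a general surface section of a Ricci limit has only these singularities.
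\end{theo}

Two necessary conditions were known. A limit is smoothable by \cite{LS}, and it is of klt type by the work of Dai and Liu \cite{DL}, which needs no polarization. Theorem \ref{thm3} shows that these two conditions are not sufficient, because all quotient surface singularities satisfy both. It also shows that the K\"ahler problem differs from the Riemannian one: Zhou \cite{Zhou} realizes a cone over every $S^3/\Gamma$ as a non-collapsed limit with nonnegative Ricci curvature. Guo, Song and Sturm \cite{GSS1}, following Sz\'ekelyhidi \cite{Sz}, proved that all K\"ahler-Einstein metrics on klt varieties define RCD spaces. Corollary \ref{cor:KE} says which of these spaces are limits of polarized manifolds. For approximation on a fixed smooth manifold see \cite{GSS2}, and for K\"ahler-Einstein metrics in $\QQ$-Gorenstein families see \cite{SSY,DGG}.

To construct the approximations we extend the Ricci current of $\omega$ to the nearby fibres and solve Monge-Amp\`ere equations there. When $\kappa>0$ we use the continuity path of \cite{CDS}, and close it by compactness and uniqueness. For the converse we use $L^2$ extension to produce a klt boundary which deforms with the manifolds. The minimal model program then gives a degeneration with irreducible central fibre on which the anticanonical class is controlled, and irreducibility forces the inequality in $(S_\kappa)$.

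Throughout, and in all the statements above, we allow $(L,\omega,\kappa)$ to be replaced by $(L^k,k\omega,\kappa/k)$. We may thus assume that $X\subset\PP^N$, $L=\cO(1)$ and $\omega=\FS+\ddb\varphi$, where $\FS=\ddb\log\|Z\|^2$. We write $\omega_\xi=\FS+\ddb\xi$. The inequality $\Ric(\omega)\geq\kappa\omega$ means that in coordinates on $X_{reg}$ we have $\omega^n=e^{-\psi}dV$, with $\psi\in L^1_{loc}$ and $\ddb\psi\geq\kappa\omega$.

\begin{defi}\label{def:limit}
We say that $\omega$ is a Ricci limit if there are smooth connected subvarieties $M_i\subset\PP^N$ and K\"ahler metrics $\omega_i=\FS+\ddb\varphi_i$ on them such that
\begin{enumerate}
\item $M_i\to X$ in the Hilbert scheme, and $\varphi_i(x_i)\to\varphi(x)$ whenever $x_i\to x$;
\item $\Ric(\omega_i)\geq-A\omega_i$ and ${\rm diam}(M_i,\omega_i)\leq A$ for a constant $A$.
\end{enumerate}
\end{defi}

By Proposition \ref{prop:LS}, this describes all Gromov-Hausdorff limits of polarized manifolds satisfying the second condition.

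\section{Proof of Theorem \ref{thm2}: the approximation}\label{sec2}

In this section we prove the first half of Theorem \ref{thm2}, which contains the ``if'' part of Theorem \ref{thm1}. There are three things to do:
\begin{enumerate}
\item obtain estimates and compactness for metrics on subvarieties close to $X$;
\item extend the volume form of $\omega$ to the fibres $X_t$, keeping the lower Ricci bound;
\item solve the Monge-Amp\`ere equations and identify the limit.
\end{enumerate}

Near a point where a family is smooth over its base, we compare different fibres by holomorphic product charts. On the smooth part of an $n$-dimensional subvariety of $\PP^N$, the maximal minors $J_a$ of the matrix $(Z,\partial Z/\partial z_1,\dots,\partial Z/\partial z_n)$ are sections of $K+(n+1)L$ without common zero, and
\begin{equation}\label{eq:J}
\FS^n=c_n\sum_a|J_a|^2,\qquad \Ric(\FS)\leq(n+1)\FS .
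\end{equation}
We denote monomials in the $J_a$ by $J^I$.

The first lemma is used in both halves of the paper.

\begin{lem}\label{lem:sup}
Let $\cY\subset\PP^N\times B$ be a projective family and let $b_i\to b$ in $B$. Suppose that the fibres $M_i$ over $b_i$ are smooth and connected of dimension $n$, that the fibre $Y$ over $b$ is irreducible of dimension $n$, and that $\cY\to B$ is smooth along a dense Zariski open set $U\subset Y$. If $v_i$ is $\FS$-plurisubharmonic on $M_i$ and $\sup v_i=0$, then the $v_i$ are bounded in $L^1_{loc}$ along $U$.
\end{lem}

\begin{proof}
Otherwise, since $U$ is connected, a subsequence tends to $-\infty$ locally uniformly along $U$. Take a linear projection $p$ to $\PP^n$ whose centre misses $Y$. For large $i$ it is finite on $M_i$, and $\hat v_i=v_i+\log(\|Z\|^2/\|pZ\|^2)$ differs from $v_i$ by a uniformly bounded amount. The maximum of $\hat v_i$ over the fibres of $p$ is $\FS$-plurisubharmonic on $\PP^n$ and has bounded supremum, so it is bounded in $L^1$. But it tends to $-\infty$ locally uniformly outside $p(Y\setminus U)$, a contradiction.
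\end{proof}

\begin{prop}\label{prop:est}
Let $M_i\to X$ in the Hilbert scheme, with $M_i$ smooth, and let $\omega_i=\FS+\ddb\varphi_i$ satisfy $\Ric(\omega_i)\geq-A\omega_i$.
\begin{enumerate}
\item If $\osc\varphi_i\leq A$, then $\omega_i\geq c\,\FS$ with $c=c(n,A)>0$.
\item If $f_i=\omega_i^n/\FS^n$ has norm at most $A$ in $L^p(\FS^n)$, with $p>1$, then for large $i$ both $\osc\varphi_i$ and the diameter are bounded in terms of $X\subset\PP^N$, $p$ and $A$.
\end{enumerate}
\end{prop}

\begin{proof}
The first statement follows from the Chern-Lu inequality for the inclusion $(M_i,\omega_i)\to\PP^N$, by applying the maximum principle to $\log{\rm tr}_{\omega_i}\FS-3\varphi_i$.

For the second, let $v$ be $\FS$-plurisubharmonic on $M_i$ with $\sup v=0$. Choose a projection $\pi$ to $\PP^n$ and define $\hat v$ as in Lemma \ref{lem:sup}. The sum $w$ of $\hat v$ over the fibres of $\pi$ is $(\deg X)\FS$-plurisubharmonic on $\PP^n$, and $v\geq w\circ\pi-C$. Lemma \ref{lem:sup} gives $\sup w\geq-C$. The Skoda-Tian inequality on $\PP^n$ therefore bounds $\int e^{-\alpha v}\pi^*\FS^n$ for a fixed $\alpha>0$. By (\ref{eq:J}), $\FS^n$ is dominated by a sum of finitely many forms $\pi^*\FS^n$, so $\int e^{-\alpha v}\FS^n\leq C$. With this inequality, Ko\l odziej's estimate in the uniform form \cite[Theorem A]{DGG} bounds the oscillation of every potential whose Monge-Amp\`ere density is bounded in some $L^q$, $q>1$.

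For the diameter we use the method of Fu, Guo and Song \cite{FGS}. Let $V$ be the volume of a unit ball $B(x,1)$ of $\omega_i$, and put $q=(p+1)/2$. Let $F=1+V^{-1/2q}\chi$, where $0\leq\chi\leq1$ is smooth, equal to $1$ on $B(x,1)$ and supported in $B(x,2)$. Volume comparison gives $\int F^{2q}\omega_i^n\leq C$, and so
\[
\int(Ff_i)^q\,\FS^n\leq\Big(\int F^{2q}\omega_i^n\Big)^{1/2}\Big(\int f_i^p\,\FS^n\Big)^{1/2}\leq C.
\]
By Yau's theorem we can solve $(\omega_i+\ddb h)^n=cF\omega_i^n$. Here $c\geq C^{-1}$, and $\osc h\leq C$ by the previous paragraph. The function $h-(\osc h+1)d(x,\cdot)^2$ attains its maximum inside $B(x,1)$. At that point Laplacian comparison, in the barrier sense, gives $\triangle h\leq C$, while $\triangle h\geq n(cF)^{1/n}-n$. So $V$ is bounded below. As the total volume is fixed, the diameter is bounded.
\end{proof}

We next recall the result of \cite{LS}. Let $(M_i,L_i,\omega_i)$ be polarized manifolds with $\Ric\geq-A$ and diameter at most $A$. Holomorphic sections of a fixed power of $L_i$, and their covariant derivatives, are uniformly bounded by their $L^2$ norms. There is $k$ such that the Bergman function of $L_i^k$ has a uniform positive lower bound and $L^2$-orthonormal bases define projective embeddings. Along a subsequence the images converge to a normal variety, and the embeddings converge to a homeomorphism from the Gromov-Hausdorff limit onto it. Since the limit is normal, it is also the limit in the Hilbert scheme, by Hironaka's lemma.

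\begin{prop}\label{prop:LS}
Every such sequence has a subsequence which, after rescaling by $k$, converges in the sense of Definition \ref{def:limit}. Conversely, suppose that $M_i\to X$ and that the metrics $\omega_i=\FS+\ddb\varphi_i$ have $|\varphi_i|\leq A$, $\Ric\geq-A$ and diameter at most $A$. Then along a subsequence the $\varphi_i$ converge uniformly, and the inclusions converge to a homeomorphism from the Gromov-Hausdorff limit onto $X$.
\end{prop}

\begin{proof}
In both situations $e^{-\varphi_i}=\sum|Z_a|^2_{h_i}$, where $h_i$ is a metric on $\cO(1)$ with curvature $\omega_i$. This function is bounded below, and is uniformly Lipschitz by the gradient bound. So the convergence of the potentials follows from the Arzel\`a-Ascoli theorem, once the limit space is identified with $X$. This proves the first statement.

For the second we may apply \cite{LS} to a power so large that a fixed set of polynomials gives a basis of sections on $X$ and on $M_i$, for all large $i$. By Proposition \ref{prop:est}(1) the Gram matrices of these bases are bounded above and below. Hence the orthonormal embeddings converge to an embedding of $X$.
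\end{proof}

\begin{prop}\label{prop:dist}
In Definition \ref{def:limit}, suppose that $\omega$ is a smooth K\"ahler metric on a dense Zariski open set $\Omega\subset X_{reg}$. Then $(M_i,\omega_i)$ converges to the completion of $(\Omega,d_\omega)$.
\end{prop}

\begin{proof}
Let $d$ be a subsequential limit distance on $X$. We must show that $d=d_\omega$ on $\Omega$. Distance functions $g_i$ on $M_i$ satisfy $2\sqrt{-1}\partial g_i\wedge\bar\partial g_i\leq\omega_i$. This inequality passes to weak limits in charts, so $d\leq d_\omega$.

By Bedford-Taylor convergence the limit measure is $\omega^n$, and $(X,d,\omega^n)$ is an RCD space. Let $g$ be smooth with compact support in $\Omega$. Extend it to a smooth function on $\PP^N$ which vanishes near $X\setminus\Omega$. The measures $\sqrt{-1}\partial g\wedge\bar\partial g\wedge\omega_i^{n-1}$ converge to the corresponding measure for $\omega$. Lower semicontinuity of the energy on open sets \cite[Lemma 5.8]{AH} then shows that $g\in W^{1,2}(X,d)$, with weak gradient at most $|dg|_\omega$. By approximation the same is true for Lipschitz functions with compact support in $\Omega$.

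Let $\gamma\leq0$ be the logarithm of the sum of the squared norms of equations of $X\setminus\Omega$, and put $\chi_\epsilon=\max(0,1+\epsilon\gamma)$. Since $\gamma$ is quasi-plurisubharmonic and $\varphi$ is bounded, integration by parts gives $\int|d\chi_\epsilon|_\omega^2\,\omega^n\leq C\epsilon$. Using these cut-off functions we see that $g=\min(d_\omega(x,\cdot),R)$ lies in $W^{1,2}(X,d)$ and has weak gradient at most $1$. By the Sobolev-to-Lipschitz property \cite{AGS}, $g$ is $1$-Lipschitz for $d$. Hence $d_\omega\leq d$.
\end{proof}

For the second step we need two integrability statements.

\begin{lem}\label{lem:Lp}
If $\Ric(\omega)\geq\kappa\omega$ and $f=\omega^n/\FS^n$ has a positive lower bound, then $f\in L^p(\FS^n)$ for some $p>1$.
\end{lem}

\begin{proof}
By (\ref{eq:J}), the function $u=-\log f-\kappa\varphi$ satisfies $\ddb u\geq(\kappa-n-1)\FS$ on $X_{reg}$. It is bounded above, so it extends to a quasi-plurisubharmonic function on a resolution. There $\FS^n$ is locally comparable to a sum of squares of holomorphic forms, and $\int e^{-u}\FS^n<\infty$. The strong openness theorem \cite{GZ} gives $\int e^{-pu}\FS^n<\infty$ for some $p>1$.
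\end{proof}

From now on a smoothing is embedded in $\PP^N\times C$. Replacing $\sigma$ by monomials in $\sigma$, we assume that $m\geq2$.

\begin{lem}\label{lem:plt}
Put $f_\sigma=\mu_\sigma/\FS^n$. Then $f_\sigma$ has a positive lower bound near $X$. If $\int_X\mu_\sigma<\infty$, then there is a divisor $\Delta$ as in Corollary \ref{cor:var}, and there is $p>1$ such that $\int_{X_t}f_\sigma^p\,\FS^n$ is bounded for $t$ near $0$.
\end{lem}

\begin{proof}
The function $f_\sigma^{-m}$ is comparable to $\sum_{j,|I|=m}|\sigma_jJ^I|^2$. Each $\sigma_jJ^I$ is a section of a power of $L$, and extends over the normal variety $\cX$. This gives the lower bound.

The average of $|\sum\lambda_j\sigma_j|^{-2/m}$ over unit vectors $\lambda$ is a finite multiple of $\mu_\sigma$. So some combination $s$ has $\int_X|s|^{-2/m}<\infty$. Put $\Delta=m^{-1}{\rm div}(s)$. Then $K_{\cX}+\Delta$ is $\QQ$-Cartier and $(X,\Delta|_X)$ is klt. By inversion of adjunction \cite[Theorem 5.50]{KM}, $(\cX,X+\Delta)$ is plt near $X$. Choose $g=\sigma_jJ^I$ not identically zero on $X$. For $p$ close to $1$ the pair remains plt after adding $m^{-1}(p-1){\rm div}(g)$, and
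\[
f_\sigma^p\,\FS^n\leq C\nu,\qquad \nu=|s|^{-2/m}|g|^{-2(p-1)/m}.
\]
In coordinates on a log resolution we have $t=\prod z_a^{b_a}$ and
\[
\nu\wedge|dt/t|^2\leq C\prod|z_a|^{2\alpha_a-2}\,dV.
\]
Here $\alpha_a>0$, except for the strict transform of $X$, where $\alpha_a=0$. On a fibre we eliminate one variable with $b_a>0$, choosing the one which defines $X$ if it is present. The remaining integral is bounded independently of $t$.
\end{proof}

Now assume $\Ric(\omega)\geq\kappa\omega$ and $(S_\kappa)$. The sections $\sigma$ define a rational map to a projective space $\PP^{N'}$. Let $\theta$ be $m^{-1}$ times the Fubini-Study form of that space, so that $\Ric(\mu_\sigma)=\theta+\kappa\FS$. We regard $X_t$, for $t\neq0$, as a submanifold of $P=\PP^N\times\PP^{N'}$. Fix a rational number $\kappa'\in(\kappa-1,\kappa)$, positive if $\kappa>0$, and put
\[
\Theta=\theta+(\kappa-\kappa')\FS .
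\]
This is a K\"ahler form on $P$. Let $G\subset X$ be the union of $X_{sing}$ and the common zeros of $\sigma$. Define $w$ on $X\setminus G$ by
\begin{equation}\label{eq:w}
\omega^n=e^{-\kappa'\varphi-w}\mu_\sigma .
\end{equation}
The Ricci bound shows that $w$ is $\Theta$-plurisubharmonic, and $(S_\kappa)$ shows that $w$ is bounded above. Fix $p>1$ smaller than the exponents in Lemmas \ref{lem:Lp} and \ref{lem:plt}; it does not depend on $\kappa'$.

\begin{prop}\label{prop:ext}
There are smooth strictly $\Theta$-plurisubharmonic functions $w_i$ on $P$, smooth $\FS$-plurisubharmonic functions $\tilde\varphi_i$ on $\PP^N$, and smooth fibres $M_i=X_{t_i}$ with $t_i\to0$, with the following properties. On $M_i$ the $\tilde\varphi_i$ are uniformly bounded; $w_i\to w$ and $\tilde\varphi_i\to\varphi$ in $L^1_{loc}$ along $X\setminus G$; and
\[
\int_{M_i}(e^{-w_i}f_\sigma)^p\,\FS^n\longrightarrow\int_X(e^{-w}f_\sigma)^p\,\FS^n<\infty .
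\]
\end{prop}

\begin{proof}
Let $X'\subset P$ be the closure of $X\setminus G$. Let $\gamma\leq0$ be a small multiple of the logarithm of the sum of the squared norms of equations of $G$, so that $\gamma$ is $\Theta$-plurisubharmonic. Extend $w^\eta=(1-\eta)w+\eta\gamma$ to $X'$ by $-\infty$. It is upper semicontinuous and $\Theta$-subharmonic on every holomorphic disc, so it is $\Theta$-plurisubharmonic on $X'$ by \cite{FN}.

By the theorem of Coman, Guedj and Zeriahi \cite[Theorem B]{CGZ}, a function on a subvariety of a projective manifold which is plurisubharmonic for a Hodge form extends to the ambient manifold. The extension of $w^\eta$ is a decreasing limit of smooth strictly $\Theta$-plurisubharmonic functions \cite{BK}. For $\eta\leq\eta_0$ we have $e^{-w^\eta}f_\sigma\leq Cfe^{-\eta_0\gamma}$, which is in $L^p$ if $\eta_0$ is small. Dominated convergence and a diagonal choice give $w_i$ with the required convergence on $X$ itself. The same two theorems give $\tilde\varphi_i$ decreasing to $\varphi$ on $X$.

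Now fix $i$ and let $t\to0$. All our functions converge locally uniformly along $X\setminus G$. Since $w_i$ is bounded, Lemma \ref{lem:plt} with its larger exponent shows that $(e^{-w_i}f_\sigma)^p$ is uniformly integrable on the fibres. It is therefore enough to choose $t_i$ sufficiently small.
\end{proof}

For the third step we consider, on $M_i$, the equation for a function $\xi$ and a constant $c>0$
\begin{equation}\label{eq:path}
\omega_\xi^n=c\,e^{-s\xi-(\kappa'-s)\tilde\varphi_i-w_i}\mu_\sigma,\qquad\sup\xi=0.
\end{equation}
If $\kappa\leq0$ we take only $s=\kappa'$. If $\kappa>0$ we allow $0\leq s\leq\kappa'$. A solution satisfies
\begin{equation}\label{eq:ric}
\Ric(\omega_\xi)=s\omega_\xi+(\kappa'-s)\omega_{\tilde\varphi_i}+\Theta+\ddb w_i>s\omega_\xi .
\end{equation}

\begin{prop}\label{prop:conv}
If $\xi_i$ solves (\ref{eq:path}) with parameter $s_i$, and $\osc\xi_i$ is bounded, then $\xi_i\to\varphi-\sup\varphi$ uniformly.
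\end{prop}

\begin{proof}
By Proposition \ref{prop:ext} the constants $c$ are bounded above and below, and the densities are bounded in $L^p$. By Propositions \ref{prop:est} and \ref{prop:LS} we may pass to a subsequence along which $\xi_i\to\xi$ uniformly and $s_i\to s$. Bedford-Taylor convergence and (\ref{eq:w}) give
\[
\omega_\xi^n=c\,e^{-s(\xi-\varphi)}\omega^n .
\]
We must show that $\xi-\varphi$ is constant. For $s\leq0$ this is the uniqueness of bounded solutions \cite{EGZ}.

Suppose $0<s<\kappa$. Let $E$ be the normalized Monge-Amp\`ere energy, with $E(\varphi)=0$, and let $\nu$ be the probability measure proportional to $\omega^n$. For $0<\tau\leq\kappa$ and bounded potentials $\zeta$ define
\[
D_\tau(\zeta)=-E(\zeta)-\tau^{-1}\log\int_Xe^{-\tau(\zeta-\varphi)}d\nu .
\]
We check, following \cite{Ber,BBEGZ}, that $D_\tau$ is convex along bounded geodesics $\zeta_t$. The energy $E$ is affine. The weight $\psi+\tau(\zeta_t-\varphi)$ on $-K_{X_{reg}}$ is plurisubharmonic jointly in $x$ and the complexified variable $t$. On a resolution $\tilde X$ we have $\nu\geq c\,\FS^n\geq c'|s_F|^2dV$, for some effective exceptional divisor $F$ with defining section $s_F$. After adding $\log|s_F|^2$ the weight is therefore locally bounded above, and extends to a plurisubharmonic weight on $-K_{\tilde X}+F$. The space $H^0(\tilde X,F)$ is spanned by $s_F$, whose squared norm is a constant times the integral in $D_\tau$. The plurisubharmonicity of the logarithm of the relative Bergman kernel \cite{PT} now gives the convexity.

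Consequently every solution of the critical point equation of $D_\tau$ is a minimizer. So $\varphi$ minimizes $D_\kappa$ and $D_s$, and $\xi$ minimizes $D_s$. This gives $D_s(\xi)=0\leq D_\kappa(\xi)$. H\"older's inequality gives $D_\kappa(\xi)\leq D_s(\xi)$, with equality only if $\xi-\varphi$ is constant.
\end{proof}

We can now solve (\ref{eq:path}) at $s=\kappa'$. If $\kappa\leq0$, a solution $\xi_i$ exists by the Aubin-Yau theorem. Lemma \ref{lem:sup} and Jensen's inequality on a small coordinate ball bound $c$ from above. As $e^{-\kappa'\xi_i}\leq1$, the densities are bounded in $L^p$. Proposition \ref{prop:est} then bounds $\osc\xi_i$.

If $\kappa>0$ we start at $s=0$, where Yau's theorem gives a solution. Its oscillation is bounded by Proposition \ref{prop:est}, and so tends to $\osc\varphi$ by Proposition \ref{prop:conv}. By (\ref{eq:ric}) the first eigenvalue of the Laplacian exceeds $s$, so the solution can be deformed in $s$. For fixed $i$, Yau's estimates continue the path for as long as $\osc\xi\leq\osc\varphi+1$. If equality were reached for infinitely many $i$, this would contradict Proposition \ref{prop:conv}. Hence the path reaches $s=\kappa'$ for all large $i$.

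In both cases we obtain metrics with $\Ric\geq\kappa'$ whose potentials converge uniformly to $\varphi-\sup\varphi$. For large $i$, the $L^p$ norms of their densities are bounded by a constant independent of $\kappa'$. By Proposition \ref{prop:est} so are their diameters. Letting $\kappa'\to\kappa$ and taking a diagonal sequence proves the first half of Theorem \ref{thm2}.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}: the converse}\label{sec3}

Let $(M_i,\omega_i)$ be as in Definition \ref{def:limit}, with $\Ric(\omega_i)\geq\kappa_i\omega_i$, where $\kappa_i\leq\kappa$ and $\kappa_i\to\kappa\in\QQ$. For Theorem \ref{thm1} we can take $\kappa_i=\kappa$. Again there are three things to do:
\begin{enumerate}
\item find pluri-anticanonical sections on $M_i$ whose limit defines a klt pair;
\item use them to construct a birational model of the degeneration with irreducible central fibre;
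\item compare $\omega_i^n$ with a volume form $\mu_\sigma$ on that model.
\end{enumerate}

We first check the Ricci bound. By Proposition \ref{prop:est} we have $\omega_i\geq c\,\FS$. In a chart along $X_{reg}$ write $\omega_i=\ddb\rho_i$, with $\rho_i$ uniformly convergent, and $\omega_i^n=e^{-\psi_i}dV$. The plurisubharmonic functions $\psi_i-\kappa_i\rho_i$ are uniformly bounded above. They cannot tend to $-\infty$, since the total volume is fixed. So along a subsequence $\psi_i\to\psi$ in $L^1_{loc}$ and almost everywhere. By Fatou's lemma $e^{-\psi}$ is locally integrable, and by \cite{GZ} so is a slightly higher power. The semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK} then gives $e^{-\psi_i}\to e^{-\psi}$ in $L^1_{loc}$. Thus $\omega^n=e^{-\psi}dV$ and $\Ric(\omega)\geq\kappa\omega$. By Lemma \ref{lem:Lp}, $f=\omega^n/\FS^n$ lies in $L^p$ for some $p>1$.

Fix a rational number $\kappa'<\kappa$, positive if $\kappa>0$.

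\begin{prop}\label{prop:OT}
For $m$ sufficiently large and divisible there are, along a subsequence, sections $s_i\in H^0(M_i,-m(K+\kappa'L))$ which converge to a section $s$ on $X_{reg}$ with $\int_X|s|^{-2/m}<\infty$.
\end{prop}

\begin{proof}
Write $-m(K+\kappa'L)=K+F+(n+1)L$, where
\[
F=-(m+1)K-(m\kappa'+n+1)L .
\]
Give $F$ the metric determined by $\omega_i^n$ and $\varphi_i$. Its curvature is at least $((m+1)\kappa_i-m\kappa'-n-1)\omega_i$, which is nonnegative when $m$ and $i$ are large.

Given $x\in M_i$, choose orthonormal linear forms $z_1,\dots,z_n$ which vanish at $x$, cut $M_i$ transversally, and satisfy $|dz_1\wedge\dots\wedge dz_n|^2\geq c\,\FS^n$ at $x$. We apply the Ohsawa-Takegoshi-Manivel theorem \cite[Theorem 4.1]{Dem} to the section $e^{-1}(z_1,\dots,z_n)$ of $L^{\oplus n}$. The factor $(n+1)L$, with its Fubini-Study metric, supplies the curvature which the theorem requires. The conclusion is that any value $u$ at $x$, with the value zero at the other intersection points, extends to a global section with squared norm at most $C_n|u|^2/|dz_1\wedge\dots\wedge dz_n|^2$.

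For fixed $m$ this norm is uniformly equivalent to $\int|s|^2(\omega_i^n)^{m+1}$, where $|s|^2$ is regarded as the $(-m)$-th power of a volume form. An orthonormal basis $(s_{ij})_j$ therefore satisfies
\begin{equation}\label{eq:OT}
\sum_j|s_{ij}|^2(\omega_i^n)^{m+1}\geq c\,\FS^n,
\end{equation}
with $c$ independent of $i$. Since $\omega_i\geq c\,\FS$, the products $s_{ij}J^I$ with $|I|=m$ are sections of $\cO(e)$, $e=m(n+1-\kappa')$, with bounded $L^2$ norms. Note that $\kappa\leq n+1$ by (\ref{eq:J}), so $e$ is large. The number of basis elements is thus bounded, and we may assume that all these products converge. The limits $s_j$ on $X_{reg}$ satisfy
\[
\Big(\sum_j|s_j|^2\Big)^{-1/m}\leq Cf^{1+1/m}\FS^n
\]
by (\ref{eq:OT}). The right hand side is integrable when $1+1/m\leq p$. Averaging over linear combinations, as in Lemma \ref{lem:plt}, produces $s$.
\end{proof}

We now put the sequence into an algebraic family. Near $[X]$ the spaces of sections of $\cO(e)$ form a vector bundle over the Hilbert scheme. The tuples $(M_i,(s_iJ^I)_I)$ form a convergent sequence in a direct sum of copies of this bundle. By Noetherian induction we may assume that all subsequences have the same Zariski closure, which is then irreducible. Let $B$ be a resolution of the closure. After passing to a subsequence, the sequence lifts to points $b_i\to b$ of $B$. We shrink $B$ around $b$ whenever necessary. In particular we assume that $B$ is affine and has \'etale coordinates $t_1,\dots,t_d$ centred at $b$.

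Let $\cX_B\to B$ be the induced flat family. Its fibres are normal, so $\cX_B$ is normal. On the locus where it is smooth over $B$, the tautological tuple is proportional to $(J^I)$, because this holds over the Zariski dense set $\{b_i\}$. The factor of proportionality is a section of $-m(K_{\cX_B/B}+\kappa'L)$ which restricts to $s$ on $X$. Let $m\Delta$ be the closure of its divisor. Then $K_{\cX_B}+\Delta\sim_\QQ-\kappa'L$, and $(X,\Delta|_X)$ is klt.

If $\kappa>0$ we add to $\Delta$ a general effective $\QQ$-divisor with small coefficients which is $\QQ$-linearly equivalent to $\kappa'L$. In this case $K_{\cX_B}+\Delta\sim_\QQ0$, and $(X,\Delta|_X)$ is still klt.

Let $(\cX_k,\Delta_k)$ be the restriction of the family to $B_k=\{t_{k+1}=\dots=t_d=0\}$. Inversion of adjunction, applied for $k=1,\dots,d$ in turn, shows that $(\cX_k,\cX_{k-1}+\Delta_k)$ is plt and that $(\cX_k,\Delta_k)$ is klt.

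\begin{lem}\label{lem:irr}
Let $\cY$ be normal and projective over $B$. Suppose that $(\cY,\Delta_{\cY})$ is crepant birational to $(\cX_B,\Delta)$ over $B$, with $\Delta_{\cY}\geq0$. Then the fibre $Y$ of $\cY$ over $b$ is a normal irreducible variety, birational to $X$, and it carries a klt boundary.
\end{lem}

\begin{proof}
We show by descending induction that the preimage $\cY_k$ of $B_k$ is normal and has an effective boundary making it crepant birational to $(\cX_k,\Delta_k)$. Suppose that this holds for $k$, and add ${\rm div}(t_k)$ to both boundaries. The pairs remain crepant birational. Every component of $\cY_{k-1}$ now has log discrepancy at most zero. The plt pair $(\cX_k,\cX_{k-1}+\Delta_k)$ has only one such divisor, namely $\cX_{k-1}$, and its log discrepancy is zero. So $\cY_{k-1}$ is reduced and irreducible, and is the transform of $\cX_{k-1}$. It is normal by \cite[Proposition 5.51]{KM}, and adjunction supplies its effective boundary.
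\end{proof}

\begin{prop}\label{prop:model}
Suppose that either $\kappa>0$, or $\kappa_i=\kappa$ and we are allowed to decrease $\kappa$. Then there is a model $\cY$ as in Lemma \ref{lem:irr} with the following properties:
\begin{enumerate}
\item $\cX_B\dashrightarrow\cY$ is an isomorphism near $M_i$ for large $i$, and near the generic point of $X$;
\item the transform of $D=-K_{\cX_B}-\kappa L$ is $\QQ$-Cartier and semiample on $\cY$, and its sufficiently divisible multiples have the same sections as those of $D$.
\end{enumerate}
\end{prop}

\begin{proof}
In the second case take $\cY={\rm Proj}_{\cX_B}\bigoplus_{q\geq0}\cO(-qK_{\cX_B})$. This algebra is finitely generated by \cite{BCHM}, because $\cX_B$ has a klt boundary. The morphism $\cY\to\cX_B$ is small, hence crepant for $\Delta$, and it is an isomorphism over the smooth locus. The divisor $-K_{\cY}$ is ample over $\cX_B$, so $-K_{\cY}-\kappa L$ is ample over $B$ when $\kappa$ is sufficiently negative.

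Suppose now that $\kappa>0$. We claim that $D$ is nef on $M_i$ for large $i$. Indeed $M_i$ is Fano, so its cone of curves is generated by curves $R$ with $0<-K\cdot R\leq n+1$. The ratio $(-K\cdot R)/(L\cdot R)$ is at least $\kappa_i$. Fractions with positive numerator at most $n+1$ do not accumulate at $\kappa$, so the ratio is at least $\kappa$ for large $i$.

Since $\kappa'>0$, the variety $\cX_B$ is of Fano type over $B$. By \cite[Corollary 1.3.2]{BCHM} we can take a small $\QQ$-factorialization and run a terminating $D$-minimal model program over $B$. Each step is crepant for $K+\Delta\sim_\QQ0$, so Lemma \ref{lem:irr} applies to each model. No step affects $M_i$, because $D$ is nef there. For the same reason the program cannot end with a Mori fibre space. It ends with a model $\cY$ on which $D$ is nef, and hence semiample.

If the exceptional locus of some step contained the central fibre, that fibre would be covered by contracted curves. The target would then have a fibre over $b$ of dimension less than $n$, which is impossible. So every step is an isomorphism at the generic point of the central fibre.
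\end{proof}

Choose sections $\sigma_j$ of a multiple of $D$ which generate it on $\cY$. As in Section \ref{sec2} we have $\Ric(\mu_\sigma)=\theta+\kappa\FS$ on $M_i$, but now $\theta$ is pulled back by a morphism defined on all of $\cY$. Define $v_i$ by
\[
\omega_i^n=e^{-\kappa_i\varphi_i-v_i}\mu_\sigma .
\]
Writing $\epsilon_i=\kappa-\kappa_i$, the Ricci bound gives $\theta+\epsilon_i\FS+\ddb v_i\geq0$.

The rational map $\cY\dashrightarrow\PP^N$ is defined at the generic point of $Y$. It is therefore given by sections $g_a$ of a very ample line bundle which do not all vanish on $Y$. Let $\omega_{\cY}$ be a Fubini-Study form for this bundle, and put $\gamma=\log\sum|g_a|^2$. On $M_i$ we have $\ddb\gamma\geq\FS-\omega_{\cY}$. Hence the functions $v_i+\epsilon_i\gamma$ are $C\omega_{\cY}$-plurisubharmonic for a fixed $C$.

Near a general point of $Y$ these functions are uniformly bounded above, because $\omega_i\geq c\,\FS$. The fibre $Y$ is irreducible, so Lemma \ref{lem:sup} shows that they are uniformly bounded above on the whole of $M_i$. Since $\epsilon_i\to0$, passing to the limit gives
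\[
\omega^n\geq c\,\mu_\sigma\qquad\mbox{on }X_{reg}.
\]

The points of $B$ over which the fibre is singular, or over which $\cX_B\dashrightarrow\cY$ is not an isomorphism, lie in a proper closed subset. Choose a smooth curve through $b$ which is not contained in this subset, and restrict $\cX_B$ and $\sigma$ to a neighbourhood of $b$ in the curve. (If $B$ is a point then $X$ is smooth, and we take the trivial family.) This gives $(S_\kappa)$, and completes the proof of Theorems \ref{thm1} and \ref{thm2}.

\begin{proof}[Proof of Corollary \ref{cor:var}]
Necessity follows from Theorem \ref{thm1} and Lemma \ref{lem:plt}. Conversely, let $(\cX,\Delta)$ be given, over an affine curve. Take $m\geq2$ such that $m\Delta$ is integral and $m(K_{\cX}+\Delta)$ is Cartier. For $\kappa\ll0$ choose global generators $\sigma_j$ of the reflexive sheaf $\cO(-m(K_{\cX/C}+\kappa L))$. Locally this sheaf has a section with divisor $m\Delta$. As $(X,\Delta|_X)$ is klt, it follows that $\mu_\sigma$ has an $L^p$ density on a resolution of $X$, for some $p>1$. By \cite[Theorem 4.1]{EGZ} the equation $\omega_\varphi^n=e^{-\kappa\varphi}\mu_\sigma$ has a bounded solution. It satisfies $\Ric(\omega_\varphi)\geq\kappa\omega_\varphi$ and $(S_\kappa)$.
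\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KE}]
Let $\cX$ be $\QQ$-Gorenstein. Choose $\kappa$ such that $\Ric(\omega)\geq\kappa\omega$ and $-K_{\cX}-\kappa L$ is ample near $X$, and let $\sigma$ generate a Cartier multiple of this divisor. Define $v$ by $\omega^n=e^{-\kappa\varphi-v}\mu_\sigma$. On $X_{reg}$ it is plurisubharmonic for the smooth form $\theta$ on $X$. Since $X$ is normal, $v$ is bounded above, and $(S_\kappa)$ holds. If $\Ric(\omega)=\lambda\omega$ then every rational $\kappa<\lambda$ is allowed. In this case $\omega$ is smooth on $X_{reg}$ by \cite{EGZ,BBEGZ}. Proposition \ref{prop:dist} shows that all the resulting sequences have the same limit, so we can take a diagonal sequence.

Conversely, let $\omega$ be a K\"ahler-Einstein Ricci limit on a klt variety, and take $\cX$ and $\sigma$ as in $(S_\kappa)$. Near a point $x$ we trivialize $L$ and choose a generator $\tau$ of a Cartier multiple $rK_X$. Then $\omega^n\leq C|\tau|^{2/r}$. So $(S_\kappa)$ implies that one of the regular functions $\sigma_j^r\tau^m$ is nonzero at $x$. Near $x$, the divisor of this $\sigma_j$ in $\cX$ can meet $X$ only inside $X_{sing}$, which has dimension at most $n-2$. A divisor through $x$ meets the Cartier divisor $X$ in dimension $n-1$. Hence the divisor of $\sigma_j$ misses $x$, and $mK_{\cX}$ is Cartier there.
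\end{proof}

\section{Proof of Theorem \ref{thm3}}

A klt surface singularity has a $\QQ$-Gorenstein smoothing if and only if it is of \emph{class T}. This means that it is a rational double point, or a cyclic quotient $\frac1{dr^2}(1,dra-1)$ with $r\geq2$ and $(a,r)=1$ \cite[Proposition 3.10]{KSB}. In the second case $rK$ is Cartier.

Suppose that the surface $X$ carries a Ricci limit, and take $(\cX,\Delta)$ as in Corollary \ref{cor:var}. Since $X$ has a klt boundary, it has quotient singularities. Form the small modification $\cY={\rm Proj}_{\cX}\bigoplus\cO(-qK_{\cX})$. By Lemma \ref{lem:irr} its central fibre $Y$ is a klt surface. The family $\cY$ is a $\QQ$-Gorenstein smoothing of $Y$, so $Y$ has singularities of class T. Moreover $-K_Y$ is ample over $X$. The restriction on the singularities of $X$ therefore follows from the next proposition. Contractions of this kind have been studied in connection with semistable flips, and closely related results are in \cite{Pro,HTU}. We give a direct proof.

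\begin{prop}\label{prop:T}
Let $Y\to X$ be a projective birational morphism of klt surfaces. If $Y$ has singularities of class T and $-K_Y$ is ample over $X$, then every singularity of $X$ is a cyclic quotient or a rational double point.
\end{prop}

\begin{proof}
We begin with some formulae for the resolution chain $\Gamma$ of $\frac1{dr^2}(1,dra-1)$, $r\geq2$. For a curve $E$ in $\Gamma$, let $p,q$ be the determinants of the two parts of $\Gamma\setminus E$, the empty part having determinant $1$. Let $a_E$ be the log discrepancy of $E$, and let $g_E$ be the corresponding diagonal entry of the inverse of minus the intersection matrix. Then
\begin{equation}\label{eq:ag}
a_E=\frac{p+q}{dr^2}\in\frac1r\mathbb Z\cap(0,1),\qquad g_E=\frac{pq}{dr^2}.
\end{equation}
Since $pq\geq p+q-1$ and $1-a_E\geq1/r$, we have
\begin{equation}\label{eq:g}
1-g_E\leq1-a_E+r^{-2}\leq(1-a_E)(1+1/r).
\end{equation}

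Suppose that $x\in X$ is neither cyclic nor a rational double point. Its minimal resolution $\tilde X$ has a curve $E$ which meets three others, and all its exceptional curves have log discrepancy less than $1$. By the negativity lemma, log discrepancies over $Y$ are at most those over $X$. The minimal resolution $\tilde Y$ of $Y$ dominates $\tilde X$. So every exceptional curve of $\tilde X$ appears on $\tilde Y$ in a chain of the above kind. Let $\Gamma$ be the chain containing $E$.

The curves of $\tilde Y$ over $x$ form a negative definite tree. Those which are not contracted on $Y$ are $(-1)$-curves, since $K_Y$ is negative on them. From $E$ there are three paths in the tree, in different directions, leading to its neighbours in $\tilde X$. Let $s$ be the number of these paths whose first curve is not in $\Gamma$. Then $s\geq1$, and at least $3-s$ of the two numbers $p,q$ attached to $E$ are greater than $1$.

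Each of these $s$ paths begins with a $(-1)$-curve $C_j$, followed by a curve $F_j$. A string $(-1,-2,\dots,-2,-1)$ is not negative definite. So $F_j$ is not a $(-1)$-curve, and it does not lie over a rational double point of $Y$. Thus $F_j$ lies in a chain $\Gamma_j$ of the above kind, of index $r_j\geq2$. The inequality $K_Y\cdot C_j<0$ gives $1-a_{F_j}<a_E$. In particular $1/r_j\leq\beta$, where $\beta=\min(a_E,1/2)$. By (\ref{eq:g}),
\[
1-g_{F_j}\leq a_E(1+\beta).
\]
Contract $\Gamma$ and the $\Gamma_j$. The image of $\sum C_j$ has self-intersection $s^2g_E-\sum(1-g_{F_j})$, and this must be negative. Hence
\begin{equation}\label{eq:key}
s\,\frac{pq}{p+q}<1+\min(a_E,1/2).
\end{equation}

Assume $p\leq q$ and write $a_E=h/r$, so that $h<r$ and $drh=p+q$. If $s=3$, the left side of (\ref{eq:key}) is at least $3/2$, which is impossible. If $s=2$, then $q\geq2$ and (\ref{eq:key}) forces $(p,q)=(1,2)$. Then $a_E=1/3$, and both sides equal $4/3$.

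If $s=1$, then $p\geq2$ and (\ref{eq:key}) forces $p=2$ and $q\leq5$. One part of $\Gamma\setminus E$ is then a single $(-2)$-curve. Its log discrepancy is $(1+a_E)/2$, so (\ref{eq:ag}) gives $h\equiv r$ modulo $2$. For $q=2$ the equation $drh=p+q$ has no such solution. For $q=3,4,5$ it gives $a_E=1/5,\,1/3,\,1/7$ respectively, while the left side of (\ref{eq:key}) is $6/5,\,4/3,\,10/7$. In every case we have a contradiction.
\end{proof}

If $n>2$ we cut $(\cX,\Delta)$ by $n-2$ general hyperplanes. By Bertini's theorem the result satisfies the condition of Corollary \ref{cor:var}. This proves the last statement of Theorem \ref{thm3}.

It remains to show that the listed singularities occur. Any rational double point is the only singular point of some surface in $\PP^3$, and Corollary \ref{cor:var} applies to this surface with $\Delta=0$. Any cyclic quotient singularity lies on a projective toric surface. So let $(X,L)$ be a polarized toric surface.

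Consider a singular point $\frac1r(1,a)$ of $X$, and write the continued fractions
\[
\frac ra=[a_1,\dots,a_k],\qquad\frac r{r-a}=[b_1,\dots,b_l].
\]
The class T singularity $\frac1{r^2}(1,ra-1)$ is resolved by the chain
\begin{equation}\label{eq:wahl}
[a_1,\dots,a_{k-1},a_k+b_l,b_{l-1},\dots,b_1];
\end{equation}
see \cite{HP}. On the minimal resolution of $X$, blow up $l-1$ times in succession the point where the end of the exceptional chain meets the next toric curve. If $l\geq2$, the chain becomes $[a_1,\dots,a_{k-1},a_k+1,2,\dots,2,1]$. Its entries are at most those of (\ref{eq:wahl}), so we reach (\ref{eq:wahl}) by blowing up general points of its components. Do this at every singular point, and contract the resulting chains.

We obtain a morphism $Y\to X$, where $Y$ has singularities of class T. Each exceptional curve comes from a $(-1)$-curve which meets the chains once, on a curve $E$ say, and so has $K_Y$-degree $-a_E<0$. Thus $-K_Y$ is ample over $X$. Also $-K_Y$ is effective, since we have only blown up points of the toric boundary. By Serre duality, $H^2(Y,T_Y)^*$ then embeds in the space of reflexive $1$-forms on $Y$, which is zero. Consequently local $\QQ$-Gorenstein smoothings globalize, as in \cite[Proposition 3.1]{HP}. Since $H^2(Y,\cO_Y)=0$, line bundles extend. We obtain a projective $\QQ$-Gorenstein smoothing $\cY\to C$ over which the pull-back of $L$ extends.

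The groups $H^1(Y,L^j)=H^1(X,L^j)$ vanish for $j\geq0$. So, after shrinking $C$, the sections of the powers of $L$ define a birational morphism $\cY\to\cX$ to a flat family with central fibre $X$. For large $j$ the divisor $-K_{\cY}+jL$ is ample near $Y$. Hence for small $t\neq0$ the morphism $Y_t\to X_t$ contracts only disjoint $(-1)$-curves, and $X_t$ is smooth. Take a general effective $\Delta_{\cY}\sim_\QQ-K_{\cY}+jL$ such that $(Y,\Delta_{\cY}|_Y)$ is klt, and let $\Delta$ be its image in $\cX$. The morphism is crepant for these boundaries, so $(X,\Delta|_X)$ is klt. By Corollary \ref{cor:var}, $(X,L)$ carries a Ricci limit. This completes the proof of Theorem \ref{thm3}.

\begin{rem}
The proof of necessity in Corollary \ref{cor:KE} is local, and uses only an upper bound on the volume form. So a two dimensional Ricci limit can be an orbifold metric near a singular point only if that point is of class T. For example, $\PP(1,1,3)$ carries Ricci limits, but none of its orbifold K\"ahler metrics is one.
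\end{rem}

\begin{rem}
Two questions are left open. We have assumed throughout that the K\"ahler classes are integral, and we make no claim about the larger class of limits studied in \cite{DL}. Also, the converse in Theorem \ref{thm2} is proved only for $\kappa>0$. For $\kappa\leq0$ our argument gives $(S_{\kappa'})$ for some $\kappa'\leq\kappa$, which is all that the other results need.
\end{rem}

\end{document}
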